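\documentclass[11pt]{article}
\usepackage[total={6in, 9in}]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate,indentfirst}

\newtheorem{THM}{\textbf{Theorem}}
\newtheorem{THMs}{\textbf{Theorem}}[section]
\newtheorem{LEM}{\textbf{Lemma}}
\newtheorem{CLA}{\textbf{Claim}}
\newtheorem{CON}{\textbf{Conjecture}}
\newcommand{\pf}{\noindent\textbf{Proof}.\quad}
\newcommand{\eps}{\varepsilon}
\newcommand{\ph}{\varphi}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathcal{P}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\cost}{cost}

\begin{document}
\title{Packing and counting hamiltonian cycles in tough graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\emph{\textbf{Abstract}.}
Let $G$ be a noncomplete $t$-tough graph on $n$ vertices. Chv\'atal conjectured in 1973 that $G$ is hamiltonian once $t$ exceeds an absolute constant. We prove that there is a constant $c>0$ such that, for all large $t$, the graph $G$ has $ct$ edge-disjoint hamiltonian cycles, has $(ct)^n$ hamiltonian cycles in all, and stays hamiltonian with high probability when each edge is kept with probability $\frac{\log n}{ct}$. All three bounds are best possible up to $c$. They follow from an analogue of the Nash-Williams--Tutte theorem: the natural partition condition for $r$ edge-disjoint hamiltonian cycles is sufficient up to an absolute constant factor.

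\section{Introduction}

Graphs are finite and simple, except that auxiliary graphs may have parallel edges. For a graph $G$ and $S\subseteq V(G)$, let $e(S)$ be the number of edges of $G[S]$, and let $c(G-S)$ be the number of components of $G-S$. For a family $\PP$ of disjoint vertex sets, $e(\PP)$ counts the edges that join two different members of $\PP$. We write $\delta(G)$ for the minimum degree and $\sigma_2(G)$ for the least degree sum of two nonadjacent vertices.

A graph $G$ is \emph{$t$-tough} if $|S|\ge t\cdot c(G-S)$ whenever $c(G-S)\ge2$. Chv\'atal~\cite{Ch} conjectured that for some constant $t_0$, all $t_0$-tough graphs on at least three vertices are hamiltonian. Examples of Bauer, Broersma and Veldman~\cite{BBV} force $t_0\ge\frac94$. Bauer, Broersma, van den Heuvel and Veldman~\cite{BBHV} obtained a hamiltonian cycle under the extra assumption $\delta(G)>\frac{n}{t+1}-1$. Shan~\cite{S1} obtained one under the assumption $\sigma_2(G)>\frac{2n}{t+1}+t-2$, and the term $t$ was later removed.

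\begin{THMs}[Sanka and Shan~\cite{SS}]\label{ore}
A $t$-tough graph $G$ on $n\ge3$ vertices with $\sigma_2(G)>\frac{2n}{t+1}-2$ is hamiltonian.
\end{THMs}

With no assumption on the degrees, these results need $t$ of order $\sqrt n$. For smaller $t$, Segal and Verstraete~\cite{SV} found cycles of polynomial length in $15$-tough graphs, Chen and Tang~\cite{CT} showed that $2$-tough graphs are fractionally hamiltonian, and Shan~\cite{S2} proved the conjecture for dense almost regular graphs. Polylogarithmic toughness gives an almost spanning cycle.

\begin{THMs}[Christoph, Hunter and Sudakov~\cite{CHS}]
If $t=\omega(\log^3n)$, then every $t$-tough graph on $n$ vertices has a cycle of length $(1-o(1))n$.
\end{THMs}

A second conjecture from~\cite{Ch} says that more toughness should buy proportionally more edges.

\begin{THMs}[Enomoto, Jackson, Katerinis and Saito~\cite{EJKS}]\label{factor}
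A $k$-tough graph on $n>k$ vertices with $kn$ even has a $k$-factor, and no smaller toughness suffices.
\end{THMs}

We ask for a common strengthening of the two conjectures: does toughness $O(r)$ force $r$ edge-disjoint hamiltonian cycles? Call $G$ \emph{$(C,r)$-tough} if
\[
r|S|+e(\PP)\ge Cr|\PP|
\]
for every $S\subseteq V(G)$ and every partition $\PP$ of $V(G)\setminus S$ into at least two nonempty parts. A hamiltonian cycle uses at least $|\PP|-|S|$ edges between the parts. Hence a graph with $r$ edge-disjoint hamiltonian cycles is $(1,r)$-tough. Our main result is a converse up to a constant factor.

\begin{THM}\label{main}
There is a constant $C$ with the following property. Let $r\ge1$ be an integer and let $G$ be a $(C,r)$-tough graph on $n\ge3$ vertices. Then $G$ has $r$ edge-disjoint hamiltonian cycles. Moreover, $G$ has a random hamiltonian cycle that contains each set $F$ of edges with probability at most $r^{-|F|}$.
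\end{THM}

\begin{THM}\label{tough}
There are constants $c,t_0>0$ such that every noncomplete $t$-tough graph $G$ on $n$ vertices with $t\ge t_0$ satisfies the following.
\begin{enumerate}[(1)]
\item $G$ has at least $ct$ edge-disjoint hamiltonian cycles.
\item $G$ has at least $(ct)^n$ hamiltonian cycles.
\item If the edges of $G$ are kept independently with probability $p\ge\frac{\log n}{ct}$, then the resulting graph is hamiltonian with probability $1-o(1)$ as $n\to\infty$.
\end{enumerate}
\end{THM}

Theorem~\ref{tough} contains Chv\'atal's toughness conjecture, which the proof does not assume. In particular, the degree condition of Theorem~\ref{ore} can be dropped for $t\ge t_0$. Our constants are very large, so we obtain nothing for small $t$.

The $t$th power of a long cycle is $t$-tough and $2t$-regular. It has at most $t$ edge-disjoint hamiltonian cycles and at most $(2t)^n$ hamiltonian cycles. Its random subgraph is likely to have an isolated vertex if $p\le\min\{\frac12,\frac{\log n}{10t}\}$. So each part of Theorem~\ref{tough} is best possible up to $c$. For part (1), Theorem~\ref{factor} suggests the right constant.

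\begin{CON}
As $r\to\infty$, toughness $(2+o(1))r$ forces $r$ edge-disjoint hamiltonian cycles in a noncomplete graph.
\end{CON}

The main difficulty is that no parameter grows with $n$, which rules out union bounds over the vertices. We split $G$ into weak expanders and a sparse remainder. In each expander we build a \emph{hub}, which closes any system of paths ending at its ports into one cycle. The ports must form a constant fraction of the expander. The hub therefore works in rounds, each halving the number of loose paths, and later rounds live in sparser and sparser minors.

Several ideas are borrowed. The expanders are chosen in the manner of Koml\'os and Szemer\'edi~\cite{KSz}. Hubs are absorbers in the sense of R\"odl, Ruci\'nski and Szemer\'edi~\cite{RRS}; they play the role of the linking structures in~\cite{DMMPS}, and our switches resemble the absorbers in~\cite{KO}. Cuts are counted by Karger's random contraction~\cite{KS}; Hartarsky, Severo and Teixeira~\cite{HST} use a closely related process under an isoperimetric hypothesis. Repeated halving with the local lemma appears in~\cite{BL}, and the short trails in Lemma~\ref{reducer} come from~\cite{GHK}. The expanders are joined along an Euler tour as in~\cite{S2}, with parities corrected as in~\cite{Ja}.

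Section 2 develops the tools and constructs the hubs. Section 3 proves Theorem~\ref{main} and deduces Theorem~\ref{tough}.

\section{Preliminary results}

The constants implied by $O$, $\Omega$ and $\Theta$ in a conclusion depend only on those in the hypotheses. The parameters $k,q,d,\ell$ are sufficiently large, and we do not round large numbers to integers. Put $\gamma=10^{-6}$. The classical theorems on flows, matchings and edge-colorings that we use can be found in~\cite{Sch}.

A \emph{weighted graph} $x$ on $V$ is a symmetric nonnegative matrix. Put $x(v,S)=\sum_{u\in S}x_{vu}$, and call $x(v)=x(v,V)$ the degree of $v$. We write $x|_S$ and $x-S$ for the restrictions to $S$ and $V\setminus S$, and $x_S$ for the part of $x$ on the edges meeting $S$. The \emph{double cover} $\hat x$ has vertices $v^+,v^-$ for $v\in V$ and weight $x_{uv}$ on $u^+v^-$. For $g\colon V\to[0,1]$, let
\[
x[g]=\sum_{u,v\in V}x_{uv}\,g(u)(1-g(v)).
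\]
We identify a set with its indicator function, so $x[S]$ is the weight of the cut at $S$. An edge $uv$ contributes to $x[g]$ its weight times $g(u)(1-g(v))+g(v)(1-g(u))$. This factor is $1$-Lipschitz in $g(u)$, and it is at least $|g(u)-g(v)|$ and at least $\min\{g(u),1-g(u)\}$.

We say that $x$ has \emph{growth} $\theta s^\alpha$ if $x[S]\ge\theta|S|^\alpha$ whenever $|S|\le|V|/2$. A \emph{bond} is a nonempty set $S$ with $|S|\le|V|/2$ such that $S$ and $V\setminus S$ both induce connected graphs. If $x$ is bipartite with sides $V^+,V^-$, put $\langle b,g\rangle=\sum_{v\in V^+}b(v)g(v)-\sum_{v\in V^-}b(v)g(v)$. We record four facts.

\begin{enumerate}[(F1)]
\item If $x$ has degrees $\Theta(1)$ and growth $\theta s^\alpha$ with $\alpha\le1$, and $\|g\|_1,\|1-g\|_1\ge s=\Omega(1)$, then $x[g]=\Omega(\theta s^\alpha)$. Indeed, $S=\{g\ge\frac12\}$ satisfies $\|g-S\|_1+x[S]=O(x[g])$. Either $\|g-S\|_1\ge s/2$, or both $S$ and $V\setminus S$ have at least $s/2$ vertices.
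\item If $x$ has degrees $O(1)$, $x|_{V_0}$ has growth $\Omega(s^{1/2})$, and $x(v,V_0)=\Omega(1)$ for all $v$, then $x$ has growth $\Omega(s^{1/2})$. Indeed, if $|V_0\cap S|$ or $|V_0\setminus S|$ is less than a small multiple of $|S|$, then $x[S]=\Omega(|S|)$.
\item In a connected graph, the cut at any set $S$ is a disjoint union of cuts at bonds $S_i$, and $S-\sum_i\pm S_i$ is constant for suitable signs. So to bound a cut weight, a directed cut weight, or a linear form vanishing on constants by a multiple of $x[S]$, it suffices to consider bonds and their complements.
\item If $x$ is bipartite, $\eps\le1$, and $|\langle b,S\rangle|\le\eps x[S]$ for all $S\subseteq V$, then some $z=(1\pm\eps)x$ has degrees $x(v)+b(v)$. This is Gale's theorem on feasible flows.
\end{enumerate}

\subsection{Random choices}

We use the local lemma in the following form; see~\cite{AS}, and~\cite{HSS} for the last sentence.

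\begin{LEM}\label{lll}
Consider independent variables indexed by $i$, numbers $0<\eta_i\le\frac12$, and events $A$, each determined by a set $I(A)$ of variables. Write $\eta(I)=\sum_{i\in I}\eta_i$. If $\sum_{A:\,i\in I(A)}\Pr(A)e^{2\eta(I(A))}\le\eta_i$ for all $i$, then with positive probability no event occurs. Conditioning on this multiplies the expectation of a nonnegative function of the variables in $I$ by at most $e^{2\eta(I)}$.
\end{LEM}

With Chernoff's bound this gives the \emph{routine estimate}. Suppose that each of several sums has at most $N$ independent terms in $[0,b]$, and that each variable occurs in at most $N$ sums. Then, for $0<\eps\le1$, in some outcome every sum is within $\eps\mu+O(b\eps^{-1}\log 2N)$ of its mean $\mu$. The next lemma lets us control all cuts as well.

\begin{LEM}\label{bonds}
Let $x$ have growth $Ks^{1/2}$ and nonzero weights at least $w_0$, where $w_0\le K$. If $\lambda K\ge C_0\log(eK/w_0)$ for a suitable constant $C_0$, then $\sum_Se^{-\lambda x[S]}\le e^{-\lambda K/2}$, where $S$ runs over the bonds containing any given vertex.
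\end{LEM}

\pf Start from the partition into singletons. Repeatedly pick a smallest part $A$, choose an edge leaving $A$ with probability proportional to its weight, and merge the two parts that it joins.

Fix a bond $S$. Suppose that no edge leaving $S$ has been chosen and that $S$ is not yet a part. Then $A$ is a proper subset of $S$ or of $V\setminus S$. So the edges leaving both $A$ and $S$ have weight $b\le x[A]-w_0$. Considering $b\le x[A]/2$ and $b>x[A]/2$ separately, we get
\[
-\log\Big(1-\frac{b}{x[A]}\Big)\le\frac{2b\log(e\,x[A]/w_0)}{x[A]}.
\]
Each vertex lies at most once in a picked part of size in $[2^j,2^{j+1})$, and such a part has $x[A]\ge K2^{j/2}$. Summing over $j$, we see that $S$ becomes a part with probability at least $e^{-\lambda x[S]/4}$. These events are disjoint for distinct sets of equal size through a given vertex. Hence the sum is at most $\sum_{s\ge1}e^{-3\lambda K\sqrt s/4}\le e^{-\lambda K/2}$. \qed

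\begin{LEM}\label{sample}
Let finitely many \emph{items} $\omega$ have probabilities $p_\omega\in[p_0,1]$, and let some pairs of items \emph{conflict}. A \emph{test} is a function $f$ from the items to $[0,1]$, with a precision $\eps_f\in[\eps,1]$ and an allowance $a_f\ge0$. Suppose that for every $\omega$,
\[
\sum_{\omega'\text{ conflicts with }\omega}p_{\omega'}\le\frac{\eps^2}{50}\qquad\text{and}\qquad\sum_{f:\,f(\omega)>0}e^{-\eps_fa_f/3}\le\frac{\eps^4p_0^2}{300}.
\]
Then there is a random conflict-free set $\mathcal S$ that always satisfies $f(\mathcal S)=(1\pm\eps_f)\sum_\omega p_\omega f(\omega)\pm a_f$ for all tests, and that contains each set $I$ of items with probability at most $\prod_{\omega\in I}2p_\omega$.
\end{LEM}

\pf Choose the items independently, and apply Lemma~\ref{lll} with $\eta_\omega=\eps^2p_\omega/12$. Forbid every conflicting pair. For every test $f$ and every nonempty set $A=\{f\ge s\}$ with $s>0$, forbid that $|A\cap\mathcal S|$ differs from $p(A)$ by more than $\eps_fp(A)+a_f$. By Bernstein's inequality, this event has probability at most $2\exp(-\eps^2p(A)/3-\eps_fa_f/3)$. The sets $A$ of one test form a chain, so they contribute at most $12e^{-\eps_fa_f/3}/(\eps^2p_0)$ to the sum in Lemma~\ref{lll}. Thus the conflicts and the tests each contribute at most $\eta_\omega/2$. Integrating over $s$ completes the proof. \qed

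\medskip
Two kinds of tests recur, and a bounded number of families can be imposed together.
\begin{itemize}
\item \emph{Local tests.} If each item is in the support of at most $N$ tests, then an allowance $O(\eps^{-1}\log\frac{2N}{\eps p_0})$ suffices.
\item \emph{Cut tests.} Let the items be oriented edges of a weighted graph $p$ of growth $Ks^{1/2}$, which may also have fixed edges of weight at least $p_0$. Suppose that $\eps^2K/\log(eK/p_0)$ is large. Test both directions of each bond $S$ with allowance $\eps p[S]$, as Lemma~\ref{bonds} permits. Then each direction of every cut changes by $O(\eps)p[S]$.
\end{itemize}
When $p_0$ is too small for this, we first round the probabilities.

\begin{LEM}\label{round}
Let items have weights $p_\omega\ge0$, and let $\delta$ be a sufficiently small power of $\frac12$. Suppose that each item lies in at most ten of some given sets, and is an oriented edge of at most one of some given weighted graphs of growth $\Omega(s^{1/2})$. These graphs may also have fixed edges of weight at least $\delta$. Then the weights can be replaced by random nonnegative multiples $p'_\omega$ of $\delta$ so that:
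\begin{enumerate}[(a)]
\item the weight of each given set $A$ changes by at most $\delta^{1/4}\max\{1,p(A)\}$;
\item each direction of the cut at any set $S$ changes by at most $\delta^{1/4}p[S]$;
\item $\E\prod_{\omega\in I}p'_\omega\le\prod_{\omega\in I}2p_\omega$ for every set $I$ of items.
\end{enumerate}
\end{LEM}

\pf After an arbitrarily small change, the weights are multiples of some $2^{-j}$. Move each odd multiple up or down by $2^{-j}$ at random. Let $b$ be the current value of $\max\{1,p(A)\}$ for a given set, or of $p[S]$ for a bond. A change of more than $2^{-j/3}b$ involves at most $2^jb$ variables, and by Hoeffding's inequality it has probability $O(\exp(-2^{j/3}b/2))$. By Lemma~\ref{bonds} with $w_0=2^{-j}$, we can avoid all these events using Lemma~\ref{lll} with $\eta_i=2^{-j}$. Repeat with $j-1$, and so on, until all weights are multiples of $\delta$. The relative errors add up to $O(\delta^{1/3})$, so the growth persists throughout. The expectation in (c) increases by a factor of at most $\exp(2|I|\sum_j2^{-j})$. \qed

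\subsection{Webs}

A \emph{$k$-web} is a bipartite weighted graph with degrees $\Theta(1)$, growth $\Omega(s^{1/2})$, and nonzero weights between $k^{-O(1)}$ and $O(1/k)$. A random choice at a vertex affects too many edges for Lemma~\ref{bonds} to apply directly. We therefore approximate cuts by coarser objects.

Let $x$ be a $k$-web and $\beta=k^{-\Omega(1)}$. A set $T$ is \emph{$\beta$-dominating} if $x(v,T)=\Theta(\beta)$ for all $v$. For $S\subseteq T$, the function $\ph_S(v)=x(v,S)/x(v,T)$ is called \emph{$T$-coarse}. Define a weighted graph $x^T$ on $T$ by
\[
x^T_{ab}=\sum_{u,v}\frac{x_{au}}{x(u,T)}\,x_{uv}\,\frac{x_{vb}}{x(v,T)}.
\]
Then $x^T[S]=x[\ph_S]$. By (F1), $x^T$ has growth $\Omega(\beta^{-1/2}s^{1/2})$. Its nonzero weights are at least $k^{-O(1)}$.

By the routine estimate, we can fix for each web a partition into $\sqrt k$ sets $T_j$ that are $k^{-1/2}$-dominating. A function is \emph{basic} if it is $T_j$-coarse for some $j$. For $S\subseteq V$ and $\ph_j=\ph_{S\cap T_j}$, the norm $\|S-\ph_j\|_1$ is $O(\sqrt k)\,x_{T_j}[S]$. Hence
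\begin{equation}\label{avg}
\text{the average over $j$ of }\ \|S-\ph_j\|_1+x[\ph_j]\ \text{ is }O(x[S]).
\end{equation}
In particular,
\begin{equation}\label{lin}
\text{if $\|b\|_\infty\le\eps$ and $|\langle b,\ph\rangle|\le\eps x[\ph]$ for all basic $\ph$, then $|\langle b,S\rangle|=O(\eps)x[S]$.}
\end{equation}

Lemma~\ref{sample} now admits \emph{coarse tests}. Suppose that $p_0,\eps\ge k^{-O(1)}$, and that each item carries weights $y^\omega$ of total $O(1)$ on $k^{O(1)}$ edges of $x$. For a $\beta$-dominating set $T$, we may require
\[
\sum_{\omega\in\mathcal S}y^\omega[\ph]=(1\pm\tfrac12)\sum_\omega p_\omega y^\omega[\ph]\pm\beta^{1/4}x[\ph]\qquad\text{for all $T$-coarse }\ph.
\]
Indeed, by (F3) we need only test the bonds $S$ of $x^T$. If $y^\omega[\ph_S]>0$, then $S$ contains one of $k^{O(1)}$ vertices determined by $\omega$. So by Lemma~\ref{bonds} these tests add $\exp(-k^{\Omega(1)})$ to the sum in Lemma~\ref{sample}.

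A set $Z$ is \emph{$\eps$-thin} if $x(v,Z)\le\eps$ for all $v$ and $x_Z[\ph]\le\eps x[\ph]$ for all basic $\ph$. Subsets of thin sets are thin. Suppose that each item contains $O(1)$ vertices, and that the items at each vertex have total probability at most $\rho$, where $\rho\ge k^{-1/8}$. Then local and coarse tests make the union of the chosen items $O(\rho)$-thin.

\begin{LEM}\label{delete}
Let $Z$ be $\eps$-thin in a $k$-web $x$, where $\eps$ is sufficiently small.
\begin{enumerate}[(a)]
\item If $S$ minimizes $x[S]$ among the sets that agree with it outside $Z$, then $x_Z[S]=O(\eps)x[S]$. Consequently, $x-Z$ has at least half the growth of $x$.
\item Let $b(v)=1-x(v)$. If $\|b\|_\infty\le\eps$ and $|\langle b-Z,\ph\rangle|\le\eps x[\ph]$ for all basic $\ph$, then some $z=(1\pm O(\eps))(x-Z)$ has all degrees $1$.
\end{enumerate}
\end{LEM}

\pf (a) Redefine $S$ on $Z$ by including each $v\in Z$ independently with probability $\ph_j(v)$. By minimality, $x_Z[S]\le x_Z[\ph_j]+\eps\|S-\ph_j\|_1$. Now apply~\eqref{avg}.

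(b) The function $b'(v)=b(v)-Z(v)+x_Z(v)$ vanishes on $Z$ and equals $1-(x-Z)(v)$ elsewhere. Its last term contributes at most $x_Z[\ph]$ to $|\langle b',\ph\rangle|$. By~\eqref{lin} and (a), $|\langle b',S\rangle|=O(\eps)(x-Z)[S]$ for all $S\subseteq V\setminus Z$. Apply (F4). \qed

\medskip
Put $\beta_0=k^{-1/1000}$. A set $F$ is \emph{strong} in a $k$-web $x$ if every $S\subseteq F$ has an extension $\tilde S$, with $\tilde S\cap F=S$, such that $x[\tilde S]=O(x|_F[S]/\beta_0)$. For a strong set $F$ and $\Lambda\ge1$,
\begin{equation}\label{strong}
\text{if $y\le\Lambda x$, $y|_F=x|_F$, and $y(v,F)=\Omega(1)$ for all $v$, then $y[S]=\Omega(\beta_0/\Lambda)x[S]$.}
\end{equation}
To see this, let $\tilde S$ extend $S\cap F$. If $S$ and $\tilde S$ differ at $v$, then each edge from $v$ to $F$ is cut by one of them. So $\|S-\tilde S\|_1=O(y[S]+\Lambda x[\tilde S])$, while $x[\tilde S]=O(y[S]/\beta_0)$.

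\begin{LEM}\label{heights}
Let $x$ be a $k$-web with all degrees $1$. Attach to each vertex $v$ a variable $\xi_v$ from an independent family, using each variable $O(1)$ times. Let $0\le y_{uv}\le\Lambda x_{uv}$ be determined by $\xi_u$ and $\xi_v$, where $\Lambda=(\log k)^{O(1)}$. Suppose that $\E y=x$, that $\E(y(v)\mid\xi_v)=1\pm k^{-1/100}$, and that one of the following always holds:
\begin{enumerate}[(i)]
\item $y_T\ge x_T/2$ for a fixed $\beta_0$-dominating set $T$;
\item $y|_F=x|_F$ and $\E(y(v,F)\mid\xi_v)=\Omega(1)$ for a fixed strong set $F$ and all $v$.
\end{enumerate}
Then in some outcome, $y[S]\ge\beta_0^2x[S]$ for all $S$, and some $z=(1\pm\frac12)y$ has all degrees $1$.
\end{LEM}

\pf Forbid that $y(v)$, or $y(v,F)$ in case (ii), differs from its expectation given $\xi_v$ by more than $k^{-1/4}$. By Hoeffding's inequality this has probability $\exp(-k^{\Omega(1)})$.

Next let $T'$ be some $T_j$, or $T$ in case (i), and say that $T'$ is $\beta$-dominating. For each bond $S$ of $x^{T'}$ and $\ph=\ph_S$, forbid that
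\[
(y-x)[\ph]\qquad\text{or}\qquad\sum_{u\in V^+,\,v\in V^-}(y-x)_{uv}(\ph(u)-\ph(v))
\]
exceeds $\beta^{1/8}x[\ph]$ in absolute value. These sums involve $k^{O(1)}x[\ph]$ variables. One variable changes them by $O(\Lambda)$, and these changes total $O(\Lambda x[\ph])$. By McDiarmid's inequality, the event has probability at most $4\exp(-\Omega(\beta^{1/4}\Lambda^{-2}x[\ph]))$. Since $x^{T'}$ has growth $\Omega(\beta^{-1/2}s^{1/2})$, Lemmas~\ref{lll} and~\ref{bonds}, with all $\eta_i$ equal to a large power of $1/k$, give an outcome avoiding every event.

In case (ii), the bound on $y[S]$ follows from~\eqref{strong}. In case (i), put $\ph=\ph_{S\cap T}$. Then $\|S-\ph\|_1=O(y[S]/\beta_0)$ and $x[\ph]\le2y[\ph]$, so $x[S]=O(y[S]/\beta_0)$. Finally, $b(v)=1-y(v)$ satisfies $|\langle b,S\rangle|=O(k^{-1/100})x[S]\le y[S]/2$ by~\eqref{lin}. Apply (F4). \qed

\medskip
Given a set $F$ of vertices and a family $M$ of disjoint pairs outside $F$, an \emph{$L$-labeling} gives each vertex outside $F$ a height in $\{1,\dots,L\}$ and makes it a \emph{sender} or a \emph{receiver}. Each pair of $M$ must consist of a sender and a receiver of the same height. In a uniformly random labeling, the pairs and the unpaired vertices are labeled independently.

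\begin{LEM}\label{reducer}
Let $L=1000$. Let $B$ be a multigraph on $V$ such that $x=k^{-4}B$ is a $k$-web with degrees $1\pm O(1/k)$ and growth $\Omega(s^{2/3})$. Let $d$ be large in terms of $k$, and let functions $f\colon V\to[0,1]$ be given, at most $e^{\sqrt d}$ of them nonzero at any vertex. Then there are a set $F$ with $f(F)\le f(V)/100+3d$ for all $f$, a coloring of $E(B)$ by $0,\dots,L$, and a partition of $E(B)$ into monochromatic trails of length $O(k^4)$, with the following property.

However the trails are directed, there is $Z\subseteq F$ such that every family $M$ of disjoint pairs outside $F$, each pair within one side of $B$, admits an $L$-labeling and an \emph{ascending} perfect matching of $B-Z$. This means that each matching edge of color $c$ starts in $F$ or at a sender of height at most $c$, and ends in $F$ or at a receiver of height greater than $c$.
\end{LEM}

\pf \emph{The set $F$.} Define $p$ by $\beta_0+(1-\beta_0)p=2/L$. Apply Lemma~\ref{sample} three times, choosing $T\subseteq V$ with probability $\beta_0$, then $F^+\subseteq V^+$ and then $F^-\subseteq V^-$ with probability $p$. Put $F=T\cup F^+\cup F^-$. Local tests make $T$ $\beta_0$-dominating and give $x(v,F)=2/L\pm k^{-1/4}$. The given functions are tested with precision $1$ and allowance $d$.

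We also impose $T$-coarse tests. When choosing $F^+$, a vertex carries all its edges. When choosing $F^-$, it carries its edges to $F^+$. Then $x|_F[\ph]=\Omega(x[\ph])$ for all $T$-coarse $\ph$. For $S\subseteq F$ and $\ph=\ph_{S\cap T}$, we have $\sum_{v\in F}|S(v)-\ph(v)|=O(x|_F[S]/\beta_0)$, and hence $x[\ph]=O(x|_F[S]/\beta_0)$. Rounding $\ph$ at random outside $F$ shows that $F$ is strong.

\emph{Colors and trails.} Color the edges avoiding $F$ by $1,\dots,L-1$, and the edges with one end in $F$ by $0$ and $L$. As $B$ is bipartite, each of these two colorings can be balanced to within one edge at every vertex. The edges inside $F$ get color $0$ and are trails by themselves.

In each of the other $L+1$ classes, begin with trails of length one. Regard the trails as edges and orient them so that in- and out-degrees differ by at most one. Then concatenate in pairs the trails leaving each vertex. A vertex with $j$ trail ends retains at most $(j+3)/2$. After $\lceil\log_2(2k^4)\rceil$ repetitions, it has at most four. So however the trails are directed, in- and out-degrees differ by at most four in each class.

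\emph{The set $Z$.} Fix the directions. Among the edges with one end in $F$, double the weight of those of color $L$ entering $F$ and those of color $0$ leaving $F$, and delete the others. Call the result $x'$. Its degrees are $1\pm O(1/k)$, and $x'[S]=\Omega(\beta_0)x[S]$ by~\eqref{strong}. Also $x'[S]\ge|S|/2$ for $|S|\le\sqrt k$. Hence $x'$ is a $k$-web, and $F$ is strong in it. Scale $x'$ so that its degrees are $1+s(v)$ with $0\le s(v)=O(1/k)$.

Put $\eps=k^{-1/10}$, and sample an $\eps$-dominating, $O(\eps)$-thin set $R\subseteq F$. Let $h(a)=\sum_vs(v)x'_{va}/x'(v,R)\in[0,1]$ for $a\in R$, and $h=0$ elsewhere. Each edge joins opposite sides, so $|\langle s+h,\ph\rangle|=O(\frac1{k\eps})x'[\ph]$. In particular, $\langle h,1\rangle=-\langle s,1\rangle=|V^+|-|V^-|$ is an integer.

Lemma~\ref{round}, applied to $\sqrt\eps\,x'^R$ with constant $\delta$, gives a spanning tree $\mathcal T$ on $R$ whose cuts are $O(\sqrt\eps)$ times those of $x'^R$. Root $\mathcal T$. By the integrality of flows, we can round $h$ to a set $Z\subseteq R$ with $|\langle h-Z,S\rangle|<1$ whenever $S$ consists of a vertex and its descendants. Then $\langle h-Z,1\rangle=0$, and for basic $\ph$,
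\begin{align*}
|\langle h-Z,\ph\rangle|&\le\sum_{ab\in\mathcal T}|\ph(a)-\ph(b)|=O(\sqrt\eps)\sum_{a,b}x'^R_{ab}|\ph(a)-\ph(b)|\\
&=O(\sqrt\eps)\big(x'[\ph]+x'_R[\ph]/\eps\big)=O(\sqrt\eps)\,x'[\ph].
\end{align*}
Lemma~\ref{delete}(b) gives a $k$-web $z=(1\pm O(k^{-1/20}))(x'-Z)$ with all degrees $1$. The set $F\setminus Z$ is strong in $z$. Indeed, extend a subset of $F\setminus Z$ to $S\subseteq V$ with $x'[S]$ minimum. Then $x'|_F[S]=\Omega(\beta_0)x'[S]$, whereas $x'_Z[S]=O(\eps)x'[S]$.

\emph{The matching.} Given $M$, take a random $L$-labeling. For an edge $e=uv$ of $z$, put $y_e=z_e\zeta_{u,e}\zeta_{v,e}$. Here $\zeta_{v,e}=1$ for $v\in F$. For $v\notin F$, the value is $0$ except in the following cases.
\begin{itemize}
\item If $e$ has color $c\notin\{0,L\}$, then $\zeta_{v,e}=2L$ when $e$ leaves a sender $v$ of height $c$ or enters a receiver $v$ of height $c+1$.
\item If $e$ has color $L$, then $\zeta_{v,e}=L$ for senders of height $L$, and $\zeta_{v,e}=\frac L{L-1}$ for other senders.
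\item If $e$ has color $0$, then $\zeta_{v,e}=L$ for receivers of height $1$, and $\zeta_{v,e}=\frac L{L-1}$ for other receivers.
\end{itemize}
Each $\zeta_{v,e}$ has mean $1$, and adjacent vertices have independent labels. So $\E y=z$. Up to $O(k^{-1/20})$, a vertex outside $F$ has weight $\frac1L$ in each of the colors $0,L$, and weight $\frac{1-2/L}{2(L-1)}$ in each direction of each other color. Hence every label gives conditional expected degree $1\pm O(k^{-1/20})$, of which $\Omega(1)$ goes to $F\setminus Z$. By Lemma~\ref{heights}(ii), some outcome of $y$ supports a fractional perfect matching. As $B$ is bipartite, it supports a perfect matching, which is ascending. \qed

\subsection{Hubs}

A \emph{network} consists of a multigraph $D$ with degrees in $[\Delta/2,\Delta]$, called the \emph{interior}, and further vertices called \emph{terminals}. Each terminal $a$ is joined to $D$ by a nonempty set of edges, its \emph{fan}. Let $\mu_a$ be the distribution of the end in $D$ of a random edge of the fan. Let $W$ be the lazy walk on $D$ that takes each incident edge with probability $\frac1{2\Delta}$; its matrix is symmetric. For a given time $\tau\ge1$, the \emph{mass} of a set $A$ of terminals is the function $m_A=\sum_{a\in A}\mu_aW^\tau$ on $V(D)$. Inequalities between masses are pointwise. A \emph{link} is a path through $D$ between two terminals.

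\begin{LEM}\label{link}
Let $\eta=q^{-2/5}$ and $R\ge1$. Suppose that $\sum_a\mu_a=O(\frac1{Rq^2})$ and $\tau\log N\le q^{1/15}$, where $N\ge q$ bounds $\Delta$ and the fan sizes. Consider requests of the following kinds, each for a pair $(O,I)$ of disjoint sets of terminals, with every terminal in $O(1)$ requests. Then all requests can be met by internally disjoint links.
\begin{enumerate}[(a)]
\item If $jm_O\le(1-5\eta)m_I$ for a positive integer $j\le R$: link each member of $O$ to $j$ members of $I$, using each member of $I$ at most once.
\item If $j_1m_I\le m_O\le j_2m_I$ with $\frac12\le j_1\le j_2\le R$: link each member of $O$ to one member of $I$, so that each member of $I$ gets between $\lfloor(1-6\eta)j_1\rfloor$ and $\lceil(1+6\eta)j_2\rceil$ links.
\item Suppose that $m_O=(1\pm\sigma)m_I$ with $\sigma\le\frac1{10}$, that both masses are $\Theta(m)$ at time $\tau-1$, and that $W$ has growth $\theta s^{1-\gamma}$ with $\theta m^\gamma\ge q^{-1/20}$. Join $O$ to $I$ by a multigraph of links whose cuts are $(1\pm O(\eta))q$ times those of $\kappa_{ab}=\sum_vm_a(v)m_b(v)/m_I(v)$, where $a\in O$ and $b\in I$. This $\kappa$ has degrees $1\pm\sigma$ and growth $\Omega(\theta m^\gamma s^{1-\gamma})$.
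\end{enumerate}
\end{LEM}

\pf We first check the growth in (c). For $S\subseteq O\cup I$, let $g=m_{S\cap O}/m_O$ and $g'=m_{S\cap I}/m_I$, and let $g_0$ be the value of $g$ at time $\tau-1$. By laziness, $g=\Omega(g_0)$, and also $1-g=\Omega(W(1-g_0))$. Therefore
\[
\kappa[S]=\sum_vm_O\big(g(1-g')+g'(1-g)\big)\ge\sum_vm_O\,g(1-g)=\Omega(mW[g_0]).
\]
By (F1) this is $\Omega(\theta m^\gamma s_O^{1-\gamma})$, where $s_O=\min\{|O\cap S|,|O\setminus S|\}$. The same holds for $s_I$. If $|S|\le|O\cup I|/2$ and $s_O,s_I<|S|/10$, then nine tenths of $S$ lie on one side, and $\kappa[S]\ge|S|/2$.

For each request, an item is a pair of $\tau$-step walks, started from $\mu_a$ and $\mu_b$ with $a\in O$ and $b\in I$, that end at a common vertex $v$. Its probability is the product of the probabilities of the two walks times $jq/m_I(v)$, where $j=1$ in (b) and (c). Each item contains a link. Two items conflict if their walks meet. Put $q_a=jq$ on $O$ in (a), $q_a=j_2q$ on $I$ in (b), and $q_a=2q$ otherwise. Within one request,
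\begin{equation}\label{usage}
\text{the items using a given walk $P$ from $a$ have total probability at most }q_a\Pr(P).
\end{equation}
Since $W$ does not increase the maximum norm, the items through a vertex of $D$ have total probability $O(\tau/q)$. So the conflict sums are $O(\tau^2/q)\le\eta^2/50$. Also $\log(1/p_0)=O(q^{1/15})$. Apply Lemma~\ref{sample} with $\eps=\eta$. Test the degree of every terminal in every request with allowance $\eta q$, and impose cut tests in (c).

In (a), the degrees are at least $(1-2\eta)jq$ on $O$ and at most $(1-3\eta)q$ on $I$, so Hall's theorem applies. In (b), spread each member of $O$ evenly over its links, and round this fractional assignment. \qed

\medskip
We will add further tests to the application of Lemma~\ref{sample} in this proof.

A \emph{hub} in $G$ is a pair $(H,P)$ with $\emptyset\ne P\subseteq H\subseteq V(G)$ and $|P|$ even, such that for every perfect matching $M$ of new edges on $P$, the graph $G[H]+M$ has a hamiltonian cycle containing $M$. The vertices of $P$ are \emph{ports}. A port can be moved to the far end of a path attached to it, and the result is again a hub.

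From now on $k$ is a fixed constant, large enough for Lemma~\ref{reducer}. A network \emph{in $G$} is a network occurring as a minor. Its vertices, called \emph{nodes}, are disjoint subtrees of $G$, and its edges are distinct edges of $G$. A \emph{$d$-frame} consists of a nonempty set $A=A^+\cup A^-$ of vertices, called \emph{centers}, and two networks in $G$ satisfying the following conditions.
\begin{enumerate}[(R1)]
\item In each network, $100\le\Delta\le d^{20}$, and $W$ has growth $d^{-1/1000}s^{1-\gamma}$.
\item The nodes of the first network avoid $A$ and have at most $d^4$ vertices each. These vertices are called \emph{teeth}. The terminals are called \emph{legs}. They are divided among the centers, and each center is joined by an edge to each of its $k^8\pm1$ legs. Together with these edges, the first network forms a bipartite subgraph of $G$, with $A^+$ and $A^-$ on opposite sides.
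\item The second network has one terminal for each center and each tooth, containing that vertex and named after it. Its other terminals are called \emph{inputs}.
\item For each sign, the fans of the legs of $A^\pm$ cover each node of the first interior exactly once, and the fans of $A^\pm$ cover each node of the second interior exactly once. Their sizes are $d$ and $d^{204}$ respectively, with relative error at most $d^{-1/40}$ for $A^+$ and at most $1/k-d^{-1/50}$ for $A^-$.
\item The fans of the teeth have size $d^{200}$ and cover each node at most once. The fans of the inputs have size $100d^{204}$ and cover each node at most once.
\end{enumerate}
Paths in the first network will be switched on and off. The second network strings their vertices together, so that they are covered in either state.

\begin{LEM}\label{hub}
For large $d$, every $d$-frame contains a hub that avoids the inputs and has, for each input, a separate port adjacent to that input.
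\end{LEM}

\pf We use induction on $|A|$, for all large $d$ at once. Put $\tau=d^{1/200}$. Lemma~\ref{link} applies with $(q,R)=(d^{1/10},d^{4/5})$ in the first network, and with $(q,R)=(d^{20},d^{160})$ in the second. Write $\bar m$ and $m$ for the masses in the first and second network.

\medskip
\noindent\textbf{Case 1: $|A|\le d^{600}$.} The second interior has $n_2\le2d^{804}$ nodes. By (R1) and Cheeger's inequality, its spectral gap is at least $d^{-0.004}$. So $m_a=(1\pm\frac14)/n_2$ for every terminal $a$. By Lemma~\ref{link}(b), we can link any disjoint pairs of terminals.

The first interior has $n_1=\Theta(d|A|)$ nodes. After deleting at most $n_1/10$ of them, it has average degree at least $3$, and so has a cycle of length $O(\log d)$. Hence it has $|A|$ disjoint cycles. These give disjoint even cycles of $G$ consisting of teeth.

An even cycle has two perfect matchings, its \emph{states}. If it has consecutive vertices $v_0,\dots,v_4$ and we link $v_1$ to $v_3$, then one state joins $v_0$ to $v_2$ through the link, and the other joins $v_2$ to $v_4$ through it. In effect the cycle becomes shorter by two. Repeating this gives a \emph{switch}. It has four free vertices $w_1,\dots,w_4$, and it is spanned by paths joining $w_1w_2,w_3w_4$ in one state and $w_2w_3,w_4w_1$ in the other.

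Link $w_3$ of each switch to $w_1$ of the next, and take the other $2|A|+2$ free vertices as ports. Given $M$, choose the states to minimize the number of cycles. The two paths of a switch then lie on the same cycle, as otherwise changing its state would merge two cycles. So there is only one cycle, and we have a hub. There are at most $|A|$ inputs. Link them to distinct ports, and move these ports along the links.

\medskip
\noindent\textbf{Case 2: $|A|>d^{600}$.} Put $s=4d^{600}$; both interiors have at least $2s$ nodes. If $f$ is a probability vector with $\|f\|_2^2\ge4/s$, then $(f-1/s)^+$ has support of size at most $s$ and at least half the squared norm of $f$. Cheeger's inequality for this function gives $\|Wf\|_2^2\le(1-d^{-0.004})\|f\|_2^2$. Thus $\|f\|_2^2$ drops below $4/s$ within $\tau/3$ steps. So all entries of $W^{\tau-1}$ and $W^\tau$ are at most $d^{-600}$.

\smallskip
\emph{Step 1: classes.} Let $\rho=d^{-307}$ and $\rho_j=2^{-j-1}$, and let $J$ be least with $\rho_J\le\rho/d^2$. Put each center independently into at most one of the following classes, with the stated probabilities.
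\begin{itemize}
\item From $A$: a class $A_j$ of probability $\rho_j$ for each $1\le j\le J$, and a class $A'$ of probability $\rho$.
\item From $A^+$: for each $j$, a supply of $3Ld^5$ \emph{exit classes} of probability $\rho_jd^{-7}$, where $L=1000$.
\item From $A^+$, for the first network: two \emph{interior classes} of probability $\rho d^{3/2}/2$, and two \emph{helper classes} of probability $\rho d^{3/4}$.
\item From $A^+$, for the second network: two interior classes of probability $\rho d^{306}/2$, and four helper classes of probability $\rho d^{153}$.
\end{itemize}
In the first network a class stands for the set of its legs. Every sum below has at most $\exp(d^{1/100})$ terms, and each variable occurs in at most that many sums. By the routine estimate, we may assume that each sign of a class of probability $p$ has $(1\pm d^{-10})p$ times the mass of $A^+$ or $A^-$, in both networks and at both times $\tau-1$ and $\tau$. By (R4), the masses of $A^\pm$ are close to $d^{-1}$ and $d^{-204}$.

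For a node $v$ of the first network, let $m_v$ be the mass of its teeth. For a leg $a$, let $g_a=m_a+\sum_{i\le\tau}\sum_v\mu_aW^i(v)\,m_v$. Then $g_a\le d^{-595}$, and $\sum_ag_a\le2d^{-200}$ by (R4) and (R5). So we may also assume that the sum of $g_a$ over the legs of a class of probability $p$ is $O(pd^{-200})$.

\smallskip
\emph{Step 2: the first network.} Apply Lemma~\ref{link} with these requests: (c) between the two signs of each $A_j$; (c) between the two interior classes; and, for each sign, (b) from the union of the interior classes to a helper class, and (b) from this helper class to the part of $A'$ of that sign.

The requests not involving any $A_j$ produce a new first network with centers $A'$. Its interior nodes are the legs of the interior classes, each link between them being added to one of its ends. A new leg consists of an old leg of $A'$, its helpers, and their links. Each request (b) has ratio about $d^{3/4}$. Put $d'=d^{3/2}$. The new nodes have $O(d^{3/2}\tau d^4)\le d'^4$ vertices, and the new walk has growth $\Omega(d^{-0.001-308\gamma}s^{1-\gamma})$. The new fans have size $d'$, with relative error $O(d^{-1/25})$ for the positive sign and $1/k-d^{-1/50}+O(d^{-1/40})$ for the negative sign. So this network satisfies (R1), (R2) and (R4) for $d'$.

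We also test, at each node of the second interior, the mass of the teeth on the chosen links. By~\eqref{usage} and Step 1, we obtain two bounds:
\begin{itemize}
\item the teeth in the legs and links of $A_j$ have mass $O(\rho_jd^{-199.9})$;
\item the teeth of the new network have mass $O(\rho d^{-198.4})$.
\end{itemize}

\smallskip
\emph{Step 3: the rounds.} Fix $j$. The graph $\kappa$ on the legs of $A_j$ has weights below $d^{-280}$. So $\kappa[S]=(1\pm3/k)|S|$ for $|S|\le d$. By Lemma~\ref{link}(c), $\kappa[S]\ge|S|^{0.99}$ for larger sets containing at most half the legs. Give each link weight $d^{-1/10}$ and apply Lemma~\ref{round} with $\delta=\Theta(k^{-8})$. Then apply Lemma~\ref{sample} with probabilities $k^{-4}p'$ and $\eps=1/k$. Here links at a common leg conflict, and we impose cut tests for sets of centers.

We obtain a multigraph $B_j$ on $A_j$ such that the cuts of $k^{-4}B_j$ are $(1\pm O(1/k))k^{-8}$ times the corresponding cuts of $\kappa$. So $k^{-4}B_j$ has growth $\Omega(s^{2/3})$. Sets of one and two centers show that it has degrees $1\pm O(1/k)$ and weights $O(1/k)$. These implied constants do not depend on $k$. By (R2), the edges of $B_j$ correspond to internally disjoint paths of odd length, whose internal vertices are teeth.

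Apply Lemma~\ref{reducer} to $B_j$, with the functions $a\mapsto d^{600}m_a(v)$. It gives $F_j$ with $m_{F_j}\le\rho_jd^{-204}/45$, colors, and trails. Give each trail a random direction and a random rank in $\{1,\dots,d^5\}$. Write the path of an edge directed from $u$ to $v$ as
\[
u\,a_1b_1\,a_2b_2\cdots a_hb_h\,v.
\]
Let $O_{c,i}$ and $I_{c,i}$ be the sets of $a$-vertices and $b$-vertices on the paths of color $c$ and rank $i$. Reversing a trail interchanges its $a$- and $b$-vertices. So for fixed $c$, all these sets have the same expected mass, which is $O(\rho_jd^{-204.9})$. Also split the negative centers of $A_j\setminus F_j$ into two sets at random.

Call these two sets, and each $(O_{c,i},I_{c,i+1})$ with $i<d^5$, a \emph{couple}. By the routine estimate, we may assume that all the masses just considered are within $\rho_jd^{-212}$ of their means. Lemma~\ref{reducer} now gives $Z_j\subseteq F_j$.

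Let $Q_1$ be the set of inputs. Let $Q_{j+1}$ consist of $F_j$, the exit classes for $j$, and all sets $I_{c,1}$ and $O_{c,d^5}$. Then $m_{Q_1}\le d^{-204}/100$ and $m_{Q_{j+1}}\le\rho_jd^{-204}/40$.

\smallskip
\emph{Step 4: the second network.} Here $\eta=d^{-8}$. Apply Lemma~\ref{link} with the following requests, whose hypotheses follow from the mass bounds above.
\begin{itemize}
\item For each couple $(O,I)$ of round $j$, take two of the exit classes $E,E'$ for $j$. Link $O$ injectively into $I\cup E$, and $I$ injectively into $O\cup E'$. By the Mendelsohn--Dulmage theorem, some of these links form a matching that covers $O\cup I$. Keep only those.
\item For $1\le j\le J$, link $Q_j$ injectively into the positive centers of $A_j\setminus F_j$.
\item Build a new second network as in Step 2, with ratios about $d^{153}$. Link the union of the interior classes to each of the four helper classes by (b). Link two helper classes to the two signs of $A'$ by (b). Using (a), give each new tooth $2d^{147}$ helpers from the third class, and each member of $Q_{J+1}$ a set of $200d^{153}$ helpers from the fourth.
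\end{itemize}
The new interior satisfies (R1) for $d'$ as before. After trimming the fans in (R5), we have a $d'$-frame with centers $A'$, whose inputs are the enlarged terminals of $Q_{J+1}$. By induction it contains a hub $(H_{J+1},P_{J+1})$ as in the statement.

\smallskip
\emph{Step 5: assembly.} For $j=J,\dots,1$, suppose that we have a hub $(H_{j+1},P_{j+1})$ and disjoint routes from the members of $Q_{j+1}$ to distinct ports. Add to $H_{j+1}$ the centers of $A_j\setminus Z_j$ and the internal vertices of all paths of $B_j$. Each added vertex, except the positive centers outside $F_j$, is of one of two kinds.
\begin{itemize}
\item It is linked to a vertex of the other set in its couple. Then we add a path between the two vertices, through their terminals and the link.
\item It lies in $Q_{j+1}$ or is linked to a member of an exit class. Then we add a path from it along the corresponding route to a port of $P_{j+1}$.
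\end{itemize}
All these paths are disjoint. Let $H_j$ be the resulting set. Let $P_j$ consist of the positive centers of $A_j\setminus F_j$ and the ports of $P_{j+1}$ that were not reached.

Let $M$ be a matching on $P_j$. Apply Lemma~\ref{reducer} to the pairs of $M$ inside $A_j$ together with the linked pairs of negative centers. For each edge of the ascending matching, use the edges $ua_1,b_1a_2,\dots,b_hv$ of its path. For every other edge of $B_j$, use $b_1a_1,\dots,b_ha_h$. Together with $M$ and the added paths, these edges form a graph of maximum degree two.

This graph has no cycle. Indeed, a cycle would avoid $F_j$ and the paths of the second kind. Direct the edges as written above, the links from $O_{c,i}$ to $I_{c,i+1}$, and each pair from its receiver to its sender. The cycle is then a directed cycle. Give a tooth of color $c$ and rank $i$ the height $c+i/(d^5+1)$. Height never decreases along the cycle. It increases on each link between teeth and on each edge between a center and a path of $B_j$. The cycle must use one of these, a contradiction.

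Taking $M=\emptyset$ and counting ends of paths shows that $|P_j|$ is even. If $M$ is perfect, the graph consists of paths that cover $H_j\setminus H_{j+1}$ and pair up $P_{j+1}$. The hub $(H_{j+1},P_{j+1})$ closes them into one cycle. Thus $(H_j,P_j)$ is a hub, and Step 4 provides the routes from $Q_j$. Finally, move the ports of $H_1$ along the routes from $Q_1$ until they are adjacent to the inputs. \qed

\medskip
We now put a hub into an expander and cover the rest of the expander by paths between ports.

\begin{LEM}\label{close}
Let $Y$ be a graph on $X$ such that $w=Y/\ell$ has degrees $1\pm O(\ell^{-1/4})$ and $\hat w$ has growth $\Omega(s^{1-\gamma})$. Let $U\subseteq X$ have even size, and let its lift $\hat U$ be $O(\ell^{-1/10})$-thin in $\hat w$. Let $w'$ be a loopless weighted graph on $X$ with nonzero weights $\Theta(1/\ell)$, and with degrees $1$ on $U$ and $2$ elsewhere. Suppose that $w'$ vanishes inside $U$ and is positive on all other edges of $Y$. Then for every perfect matching $M$ of new edges on $U$, the support of $w'$ together with $M$ has a hamiltonian cycle containing $M$.
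\end{LEM}

\pf Give each vertex of $U$ one \emph{slot} and each other vertex two. Divide each weight $w'_{uv}$ equally among the corresponding pairs of slots. This gives a weighted graph $x$ with all degrees $1$. By Lemma~\ref{delete}(a) and (F2), both $\hat w-\hat U$ and $\hat x$ are $\ell$-webs.

Call a subgraph of $Y-U$ \emph{light} if the lifts of its slots are $o(1)$-thin in $\hat x$, and the lifts of its edges, with unit weights, form a graph $y$ with $y[\ph]=o(\hat x[\ph])$ for all basic $\ph$. Here $o(1)$ refers to $\ell\to\infty$. We first construct a light $d$-frame, where $d=(\log\ell)^{200}$.

Put $\rho=d^{-504}$. By Lemma~\ref{sample} with $\eps=d^{-100}$, choose classes of vertices of $\hat w-\hat U$, no two choices lying over the same vertex of $X$. The classes $A^+$ and $A^-$ are taken from the two sides, with probability $2\rho$. From both sides we take two classes of legs with probability $k^8\rho$, two first interior classes with probability $dk^8\rho/2$, two second interior classes with probability $d^{204}\rho/2$, and a class $Q$ of inputs with probability $\rho/d$. Test the weight from each vertex to each class, in $\hat w$ and in $\hat x$. Make the lifts of each class of probability $p$ be $O(p)$-thin in both webs.

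Regard the chosen vertices as terminals. The interior is the double cover of $Y$ with $U$ and all chosen vertices removed. By Lemma~\ref{delete}(a), its walk has growth $\Omega(s^{1-\gamma})$. At times $0$ and $1$, a two-sided class of probability $p$ has mass $(1\pm O(d^{-100}))p$. At time $1$, the classes $A^\pm$ have mass $(1\pm O(d^{-100}))\rho$.

Apply Lemma~\ref{link} with $\tau=1$, $q=d^{1/10}$ and $R=d^{205}$. Let items conflict whenever their projections to $X$ meet, which at most doubles the bound on the conflict sums. Each link projects to a path, since it has at most three internal vertices. Request (c) for each pair of interior classes. Request (b) from each class of legs to the centers of its sign, from the first interior to each class of legs, and from the second interior to each of $A^\pm$. Request (a) from $Q$ to the second interior, with $j=100d^{204}$. The projections form two networks that satisfy (R1)--(R5), except that the teeth have no fans yet. They are bipartite because they come from the double cover.

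By~\eqref{usage}, the items at an interior vertex have total probability $O(1/q)$, those at an interior edge $O(\frac1{q\ell})$, and those at a fan edge $O(Rq/\ell)$. The terminals are $O(d^{-300})$-thin. So local and coarse tests in $\hat x$ make both networks light. For the requests of the first network, the bound at a vertex is $O(\rho d^2)$. So we can also make the teeth $O(\rho d^2)$-thin.

Now sample the edges of $Y$ from teeth to the second interior classes, with probability $1/(\ell\rho d^3)$. Each tooth expects $\Theta(d^{201})$ edges, and each vertex of these classes expects $O(1/d)$. By the thinness of the teeth, the expected value of $y[\ph]$ for these edges is $O(1/d)\hat x[\ph]$. So we can choose a light set of edges with degrees $\Omega(d^{201})$ at the teeth and at most $\sqrt d$ at the other ends. Hall's theorem gives the missing fans.

Apply Lemma~\ref{hub} inside this light subgraph, and move ports into the inputs. We get a hub $(H,P)$ with $Q\subseteq P$. Let $Z$ consist of both slots of each vertex of $H\setminus P$ and one slot of each port. Any hamiltonian cycle supplied by the hub gives a perfect matching of $Z$ within the light subgraph. Hence $|\langle\hat Z,\ph\rangle|=o(\hat x[\ph])$ for basic $\ph$. Apply Lemma~\ref{delete}(b), and average the two lifts of each edge. We obtain $z=(1\pm o(1))(x-Z)$ with all degrees $1$, and $\hat z$ is an $\ell$-web.

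Let $F$ be the set of remaining slots of ports, and now put $L=d^{506}$. The remaining slots of $Q$ are $d^{-505}$-dominating. So $z(v,F)\ge\frac2{L-1}$ for all $v$, and we can sample an $\ell^{-1/1000}$-dominating set $T\subseteq F$. The slots outside $F$ are paired, either by $M$ or by belonging to one vertex. Paired slots are nonadjacent. Take a random $L$-labeling and define $y$ as follows.
\begin{itemize}
\item For $u,v\notin F$, let $y_{uv}=\frac{2L^2}{L-1}z_{uv}$ if one is a sender and the other is a receiver whose height is larger by one. Otherwise let $y_{uv}=0$.
\item For $v\notin F$, let $c_v$ be the expected total of these weights at $v$, given the label of $v$. It is $0$ or $\frac L{L-1}(1-z(v,F))$. For $u\in F$, let $y_{uv}=z_{uv}(1-c_v)/z(v,F)$, which is at least $z_{uv}/2$.
\item Inside $F$, let $y=z$.
\end{itemize}
Then $\E y=z$, and all conditional expected degrees are $1$. Apply Lemma~\ref{heights}(i) to $\hat z$ and average the two lifts. Some outcome of $y$ then supports a fractional perfect matching with weights at most $\ell^{-1+o(1)}$ and growth $\Omega(\ell^{-1/500}s^{1/2})$. Every cut has weight at least $1$: use the degrees and the bound on the weights when the smaller side has at most $\sqrt\ell$ slots, and the growth otherwise. The number of remaining slots is even. By Edmonds' theorem on the perfect matching polytope, $y$ supports a perfect matching.

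This matching and the pairs form no cycle, since heights would increase around it. So they give paths that contain $M$, cover $X\setminus H$, and pair up $P$. The hub closes these paths into the required cycle. \qed

\section{Proof of Theorem~\ref{main}}

Fix a large integer $\ell$, and put $C=\ell^{20}$ and $N=\ell^{10}r$. Let $G$ be $(C,r)$-tough, with vertex set $V$. Then $G$ is connected, and the partition into singletons shows that $n>C$. For $X\subseteq V$, define
\[
\alpha^*(X)=\max_{Y\subseteq X}\big(100|Y|-e(Y)/N\big)\qquad\text{and}\qquad\psi(s)=s+s^{1-\gamma/2}.
\]
A \emph{core} is a minimal nonempty set $X$ with $\alpha^*(X)\le\psi(|X|)$. Take a maximal family of disjoint cores, and let $Z$ be the set of remaining vertices. From now on, ``core'' means a member of this family. Every nonempty $Y\subseteq Z$ has $\alpha^*(Y)>|Y|$. For a family $\PP$ of disjoint subsets of a core $X$,
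\begin{equation}\label{super}
\psi(|X|)\ge\alpha^*(X)\ge\sum_{A\in\PP}\alpha^*(A)-e(\PP)/N.
\end{equation}
For disjoint $I,S\subseteq X$, let $E(I;S)$ be the set of edges of $G[X]$ that meet $I$ and avoid $S$.

\begin{CLA}\label{expand}
Let $X$ be a core.
\begin{enumerate}[(1)]
\item $2|S|+|E(I;S)|/N\ge98|I|$ for all disjoint $I,S\subseteq X$. In particular, $|X|\ge N$.
\item Delete a set $S$ of vertices and a set $F$ of edges from the double cover of $G[X]$. If $a$ vertices then lie in components of order at most $s$, where $s\le\frac32|X|$, then $|S|+|F|/N=\Omega(as^{-\gamma/2})$.
\end{enumerate}
\end{CLA}

\pf By minimality, $\alpha^*(A)\ge\psi(|A|)$ for every proper subset $A$ of $X$. For (1), apply~\eqref{super} to $I$ and $X\setminus(I\cup S)$, and use $\psi(|X|)-\psi(|X|-j)\le2j$.

For (2), let $S_0$ and $F_0$ be the projections of $S$ and $F$. The projections of the $a$ vertices, with $S_0$ removed, form a union of components of $G[X]-S_0-F_0$. Say that $a_1$ vertices lie in bipartite ones and $a_2$ in the others, so $a_1+a_2\ge a/2-|S|$. Apply (1) with $I$ the union of the larger sides of the bipartite components, deleting $S_0$ and the smaller sides. This gives $2|S|+|F|/N\ge48a_1$.

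A nonbipartite component has a connected double cover, so it has at most $s/2\le\frac34|X|$ vertices. If $a_2>0$, apply~\eqref{super} to these components and the rest of $X\setminus S_0$. This gives
\[
2|S|+|F|/N\ge a_2\big((s/2)^{-\gamma/2}-|X|^{-\gamma/2}\big)=\Omega(a_2s^{-\gamma/2}).
\]
\qed

\medskip
We will use the following consequence of the max-flow min-cut theorem in the double cover. Given capacities $\kappa$ on the edges of $G[X]$ and $f\colon X\to[0,\infty)$, some weighting bounded by $\kappa$ has degrees $f$, provided that
\begin{equation}\label{flow}
f(I)\le f(S)+\kappa(E(I;S))\qquad\text{for all disjoint }I,S\subseteq X.
\end{equation}
For a nonnegative function $g$ on the vertices and edges of a graph, put $\cost(g)=\sum_vg(v)+\sum_eg(e)/N$.

\begin{CLA}\label{frac}
For every core $X$, the graph $G[X]$ has a fractional perfect matching $y$ with weights at most $2/N$ such that $\hat y$ has growth $\Omega(s^{1-\gamma})$.
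\end{CLA}

\pf Fix $s\le|X|$. We find a fractional matching $y_s$ of the double cover, with weights at most $1/N$, such that $y_s[S]=\Omega(|S|s^{-\gamma/2}/\log2s)$ for $|S|\le s$. Give these sets $S$ multipliers $\lambda_S\ge0$, and put
\[
m(u)=\sum_{S\ni u}\lambda_S,\qquad\dist(u,v)=\sum_S\lambda_S|S(u)-S(v)|.
\]
Let $g\ge0$ satisfy $g(u)+g(v)+g(uv)\ge\dist(u,v)$ on all edges. By linear programming duality, it suffices to prove $\cost(g)=\Omega(s^{-\gamma/2}/\log2s)\sum_um(u)$.

If $m(u)>0$, the ball of radius $m(u)/4$ about $u$ has at most $4s/3$ vertices. Indeed, each of them shares with $u$ sets of total multiplier at least $\frac34m(u)$. Put $\delta=1/(4\lceil\log_22s\rceil)$. Among the remaining vertices, take $u$ with $m(u)$ largest and positive. For some integer $i\ge0$ with $(i+1)\delta\le\frac14$, the ball of radius $(i+1)\delta m(u)$ has at most twice as many remaining vertices as the ball of radius $i\delta m(u)$. Let $K_u$ be the set of remaining vertices in the smaller ball, remove the larger ball, and repeat.

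Put $h_u(v)=(\delta m(u)/2-\dist(v,K_u))^+$ and $h=\max_uh_u$. We have $\dist(K_u,K_{u'})\ge\delta\max\{m(u),m(u')\}$. So the supports of the functions $h_u$ are disjoint, and $h(v)+h(v')\le\dist(v,v')$ for $v,v'$ in different supports. Each support has at most $4s/3$ vertices. Moreover, $h$ is $1$-Lipschitz and $\sum h\ge\frac\delta4\sum m$.

For $\theta>0$, let $A_\theta=\{v:h(v)-g(v)>\theta\}$ and $S_\theta=\{v:|h(v)-\theta|\le g(v)\}$. Let $F_\theta$ consist of the edges from $A_\theta$ to vertices outside $A_\theta\cup S_\theta$, and the edges inside $A_\theta$ between different supports. An edge $e$ lies in $F_\theta$ for a set of $\theta$ of measure at most $2g(e)$. After deleting $S_\theta$ and $F_\theta$, the set $A_\theta$ is a union of components of order at most $4s/3$. Integrating Claim~\ref{expand}(2) over $\theta$ gives $\cost(g)\ge\Omega(s^{-\gamma/2})\sum_v(h(v)-g(v))$. This proves the required bound.

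Add the matchings $y_s$ for $s=\min\{2^j,|X|\}$, $j\ge0$, with coefficients $\frac1{4(j+1)^2}$, and average the two lifts of each edge. The result has the required growth and degrees at most $\frac12$. By Claim~\ref{expand}(1) and~\eqref{flow}, further weights of at most $1/N$ raise all degrees to $1$. \qed

\medskip
The next three claims prepare the paths that will cover $Z$ and join the cores.

\begin{CLA}\label{arcs}
There are weights $a_{zv}\in[0,1/N]$, for $z\in Z$ and $zv\in E(G)$, such that $\sum_va_{zv}=\ell$ for all $z\in Z$ and $\sum_za_{zv}\le1$ for all $v\in V$. In particular, $Z\ne V$.
\end{CLA}

\pf Otherwise the max-flow min-cut theorem gives $Y\subseteq Z$ and $S\subseteq V$ with $|S|+b/N<\ell|Y|$, where $b$ counts the adjacent pairs in $Y\times(V\setminus S)$. Since $\alpha^*(Y)>|Y|$, some $Y'\subseteq Y$ has $|Y'|>|Y|/100$ and $e(Y')\le100N|Y'|$. Delete $S\setminus Y'$, and let $\PP$ consist of the singletons of $Y'$ and the set of all other remaining vertices, if there are any. As $n>C$, there are at least two parts. But
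\[
r|S|+e(\PP)\le r|S|+b+e(Y')\le100(\ell+1)N|Y'|<Cr|\PP|,
\]
a contradiction. \qed

\begin{CLA}\label{cert}
There is a weighting $\Gamma$ of $G$ with degrees at most $1$ and weights at most $1/N$ that has the following property. If $V$ is partitioned into $j$ parts, each containing a core and none splitting a core, then the edges between the parts have weight at least $\ell^2(j-1)$.
\end{CLA}

\pf Take a tree whose vertices are the cores, and replace each of its edges by a path of $G$ between the two cores. The resulting multiset of edges crosses every such partition at least $j-1$ times. We seek $\Gamma$ as $\ell^2$ times a convex combination of these multisets. Let $g\ge0$, and give each edge $uv$ the length $g(u)+g(v)+g(uv)$. By duality, it suffices to find one multiset of length at most $\cost(g)/\ell^2$.

Let $h(v)$ be the distance from $v$ to the nearest core. We have $h(z)\le g(z)+g(v)+g(zv)+h(v)$. Multiplying by $a_{zv}$ and summing gives $\sum h\le2\cost(g)$.

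For $\theta>0$, join two cores if their distance is at most $\theta$, and let $j_\theta$ be the number of components. The shortest tree has length $\int_0^\infty(j_\theta-1)\,d\theta$. Assign each vertex of $Z$ to a nearest core, which partitions $V$ into $j_\theta$ parts. An edge between two parts meets $S_\theta=\{v:g(v)+h(v)>\theta/3\}$ or belongs to $F_\theta=\{e:g(e)>\theta/3\}$. At most $|S_\theta|/N$ parts lie inside $S_\theta$. Applying toughness to the other parts gives
\[
j_\theta-1\le\frac{|S_\theta|}N+\frac{r|S_\theta|+|F_\theta|}{Cr}.
\]
The integral of the right side is $O(\ell^{-10})\cost(g)$. \qed

\medskip
We now merge the cores into \emph{clusters}, starting with one cluster for each core. Whenever an unclustered vertex $z$ has $\sum_{v\in K}a_{zv}\ge\ell/2$ for a cluster $K$, call the current vertices of $K$ the \emph{children} of $z$, and add $z$ to $K$.

When no such vertex exists, define the \emph{connectors} between distinct clusters as follows. If $u$ and $v$ lie in distinct clusters, an edge $uv$ is a connector of weight $\Gamma_{uv}$, and a path $uzv$ with $z$ unclustered is a connector of weight $a_{zu}a_{zv}/\ell^2$. Thus the connectors form a weighted graph on the clusters.

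\begin{CLA}\label{merge}
Suppose that no vertex can be added to a cluster. If there is one cluster, it is $V$. Otherwise, some set of at least two clusters induces a graph of growth $\Omega(\ell^2s^{1/2})$.
\end{CLA}

\pf Let $Z'$ be the set of unclustered vertices. The weights $a_{zv}$ inside $Z'$ total at most $|Z'|$. So at least half the vertices of $Z'$ send weight at least $\ell-2$ to the clusters. This proves the first assertion. Each of these vertices sends less than $\ell/2$ to any one cluster, so it is the middle vertex of connectors of total weight at least $\frac15$.

Suppose that there are $j\ge2$ clusters. Add $Z'$ to one of them and apply Claim~\ref{cert}. The edges between clusters have $\Gamma$-weight at least $\ell^2(j-1)-|Z'|$. Hence the connectors have total weight at least $\ell^2j/20$. Take a smallest set of $s\ge2$ clusters spanning weight at least $\frac{\ell^2}{20}(s-\sqrt s)$. A cut with sides of sizes $s_1\le s_2$ then has weight at least $\frac{\ell^2}{20}(\sqrt{s_1}+\sqrt{s_2}-\sqrt s)\ge\frac{\ell^2}{40}\sqrt{s_1}$. \qed

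\medskip
Record the graph given by Claim~\ref{merge}, merge its clusters, and continue until $V$ is a single cluster. No connector is recorded twice. So the recorded connectors have total weight at most $2$ at each vertex and at most $2/N$ at each edge of $G$.

We make three random choices, each for $r$ \emph{colors} at once. Every item has a color and uses one or two edges of $G$, and items using a common edge conflict. Each time, the items of one color at an edge will have total probability $O(\ell/N)$. So those of all colors have total probability $O(\ell^{-9})$. We first apply Lemma~\ref{round} with $\delta=\Theta(\ell^{-40})$, taking the items at each edge as a given set. We then discard items of weight zero and apply Lemma~\ref{sample}. After the rounding, $p_0\ge\delta$, so no estimate depends on $r$. Given the earlier choices,
\begin{equation}\label{spread}
\text{each set $I$ of items is chosen with probability at most }\prod_{\omega\in I}4p_\omega.
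\end{equation}

For the first choice, take each color and each core $X$. The items are the edges of the double cover of $G[X]$, with probabilities $\ell\hat y/2$ from Claim~\ref{frac}. Preserve the cuts in both lemmas, with $\eps=\ell^{-1/4}$. The chosen edges project to a graph $Y$ on $X$ such that $w=Y/\ell$ satisfies the hypotheses of Lemma~\ref{close}. These graphs are edge-disjoint. The next two claims make the other two choices.

\begin{CLA}\label{paths}
For each color there is a family $\mathcal J$ of disjoint paths, with ends in the cores and with $Z$ as its set of internal vertices, that satisfies the following.
\begin{enumerate}[(1)]
\item Regarded as edges between the cores, the paths form a connected graph with even degrees.
\item In each core, the set $U$ of ends has an $O(\ell^{-1/10})$-thin lift in the graph $\hat w$ of that color.
\end{enumerate}
The families are edge-disjoint and use no edge inside a core.
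\end{CLA}

\pf Put $\rho=\ell^{-1/10}$. Each color has two kinds of items. For $z\in Z$ and a child $v$ of $z$, the \emph{pick} $zv$ has probability $\rho a_{zv}$ and occupies $v$. Each recorded connector has a first and a second copy, each with probability $\rho$ times its weight, and these occupy all its vertices. Items of the same color also conflict if they occupy a common vertex. The items of one color occupying a vertex have total probability $O(\rho)$.

In the rounding, we preserve these totals, the total of the picks of each $z$ in each color, and the cuts of each copy of each recorded graph. Apply Lemma~\ref{sample} with a small constant $\eps$. Local tests give each $z$ at least two picks in each color; fix two, with ends $c_1(z)$ and $c_2(z)$. Cut tests make both copies of each recorded graph connected. Local and coarse tests make the occupied vertices $O(\rho)$-thin in each core, which will give (2).

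Fix a color. Use all edges of the chosen first copies. Give each chosen second copy one of two states: an edge $uv$ is used or not, and a path $uzv$ contributes either $zu$ or $zv$. Now process $Z$ in the reverse of the order in which its vertices joined clusters. When $z$ is reached, its degree is at most two, because the chosen items do not conflict. If the degree is one, add $zc_1(z)$. If it is zero, add $zc_1(z)$ and $zc_2(z)$.

All vertices of $Z$ now have degree two, and all others have degree at most one. Every $z\in Z$ uses $zc_1(z)$, unless it is the middle vertex of a first copy. Such a middle vertex is never picked and is not an end of a chosen connector. So following $c_1$ leads from every other vertex of $Z$ to a core, and we have a family of paths.

Starting from an end of a connector, both $c_1$ and $c_2$ stay inside the cluster that contained this end when the connector was recorded. By induction on the merges, the paths through the first copies connect all the cores.

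Change the state of a second copy with ends $u$ and $v$. This adds and removes edges alternately along the two chains that follow $c_2$ from $u$ and from $v$. So it changes the degree parities just as adding an edge between the cores at the ends of these chains would. These pairs of cores also form a connected graph. Hence the states can be chosen to make all degrees even. \qed

\begin{CLA}\label{correct}
For each color and each core $X$, there is a weighting $w'$ of $G[X]$ that satisfies the hypotheses of Lemma~\ref{close} with the corresponding $Y$ and $U$. The supports for different colors are edge-disjoint.
\end{CLA}

\pf Let $w_0$ be $w$ without the edges inside $U$. Put $f(v)=2-U(v)-w_0(v)/4\in[\frac12,2]$. Give the edges of $Y$ the capacities $10w_0$. Give capacity $1/N$ to each edge of $G[X]$ that is not inside $U$ and was not taken in the first choice, and capacity $0$ to the rest.

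We check~\eqref{flow}. The first choice took at most $N$ edges at each vertex. So Claim~\ref{expand}(1), applied to $I\setminus U$, shows that the right side of~\eqref{flow} is at least $24|I\setminus U|$. Also $w_0(v)\ge\frac12$ and $w(v,U)\le\frac1{20}$ for all $v$. So the right side is at least $\frac12|S|+10(\frac12|I\cap U|-\frac1{20}|S|)=5|I\cap U|$. The two bounds imply~\eqref{flow}.

Adding $w_0/4$ to the resulting weighting gives a weighting $w''$ with the required degrees. By Lemma~\ref{delete}(a) and (F2), its double cover has growth $\Omega(s^{1/2})$. In $\ell\hat w''$, keep the lifts of the edges of $Y$ fixed, and regard the other weights as probabilities of items. Make the third choice, preserving both directions of every cut with $\eps=\ell^{-1/4}$. Give the chosen items weight $1$. By (F4), changing the weights by factors $1\pm\frac12$ restores the degrees of $\ell\hat w''$. Divide by $\ell$ and average the two lifts of each edge. \qed

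\medskip
Fix a color. If $\mathcal J$ is empty, then $V$ is a core and Lemma~\ref{close} gives a hamiltonian cycle. Otherwise, by Claim~\ref{paths}(1), an Euler tour joins the paths of $\mathcal J$ into one cycle by means of temporary edges inside the cores. Treat the cores in turn. Deleting the temporary edges inside $X$ leaves paths that define a perfect matching $M$ on $U$. Lemma~\ref{close} replaces the deleted edges by paths of $G$ covering $X$, and we again have one cycle. At the end we have a hamiltonian cycle of $G$. By Claims~\ref{paths} and~\ref{correct}, the $r$ cycles are edge-disjoint.

It remains to bound the probability that the cycle of the first color contains a given set $F$. We may assume that $F$ has maximum degree at most two. If the cycle contains $F$, then $F$ splits into single edges and pairs of adjacent edges, used by distinct chosen items of that color. There are at most $3^{|F|}$ such splittings. In each choice, the items at a given edge have total probability $O(\ell/N)$, and those using a given pair have total probability $O(1/N^2)$. Applying~\eqref{spread} to the three choices in turn, we bound the probability by $(O(\ell/N))^{|F|}\le r^{-|F|}$. This proves Theorem~\ref{main}. \qed

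\bigskip
\noindent\textbf{Proof of Theorem~\ref{tough}}.\quad Put $t_0=12C^2$ and $r=\lfloor t/t_0\rfloor$. We show that $G$ is $(C,r)$-tough. Let $\PP$ partition $V\setminus S$ into $j\ge2$ parts, and assume $e(\PP)<Crj$. At least $j/2$ parts meet fewer than $4Cr$ of the edges between parts. Among these we can choose $i\ge j/(8Cr)$ parts with no edges between them.

If $i\ge2$, deleting $S$ and the other neighbors of these parts gives $|S|+4Cri\ge ti$. If $i=1$, the same inequality follows from Menger's theorem, since $G$ is $\lceil2t\rceil$-connected. In both cases $|S|\ge(t-4Cr)j/(8Cr)\ge Cj$, as required.

Theorem~\ref{main} now gives (1). Each hamiltonian cycle has probability at most $r^{-n}$, which gives (2). For (3) we use the theorem of Frankston, Kahn, Narayanan and Park~\cite{FKNP}. It states that if a random $n$-set contains each set $F$ with probability at most $r^{-|F|}$, then a random subset of the ground set of density $K(\log n)/r$ contains a member of its support with probability $1-o(1)$, where $K$ is an absolute constant. \qed

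\end{document}
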